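\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,a4paper]{geometry}

\newtheorem{thm}{Theorem}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\fr}{\mathfrak}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
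\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\kos}{\mathsf{k}}

\title[Rationality of the derived Hecke action]{Rationality of the derived Hecke action on the cuspidal cohomology of $\GL(n)$ over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{\bf Introduction}

A cohomological cuspidal representation $\pi$ of $\GL_n$ occurs in the cohomology of arithmetic groups in an interval of degrees $b,\dots,b+l$, with the multiplicities of an exterior algebra on $l$ generators. Extending work of Hida \cite{Hi}, Balasubramanyam and Raghuram \cite{BR} measured $L(1,\Ad^0,\pi)$ by two periods attached to the two ends of this interval, and suggested that the upper one is a regulator. Prasanna--Venkatesh \cite{PV} and Venkatesh \cite{V} then proposed an explanation of the whole interval. On complex cohomology an exterior algebra acts through differential forms. On $p$-adic cohomology the derived Hecke algebra acts, through operators built from torsion classes at auxiliary primes. They conjecture that these actions all come from a single action on \emph{rational} cohomology, by the exterior algebra on the dual of a motivic cohomology group of the adjoint motive. This is known for tori \cite{PV,V}; see also \cite{KK}. Analogues are known for the trivial eigensystem of a division algebra \cite{V,Sa} and for dihedral forms of weight one \cite{HV,DHRV}. For cusp forms in higher rank, \cite{PV} checks certain numerical consequences, assuming other conjectures.

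The conjecture makes a prediction in which no motive appears: one exterior algebra, defined over a number field and acting on rational cohomology, accounts both for the archimedean operators and for the derived Hecke operators at every $p$. In this article we prove this prediction for every cuspidal representation of regular weight of $\GL_n$ over any number field. See Thm.\,\ref{thm:rational} and Thm.\,\ref{thm:derived}. There is no assumption on the level, on $p$, or on self-duality, and Galois representations are not used.

\medskip

To state the results, let $F$ be a number field with $r_1$ real and $r_2$ complex places, and let $G=\GL_n/F$. Let $\pi$ be a cuspidal automorphic representation of $G$ having cohomology with coefficients in the algebraic representation $\cM_\lambda$. We assume throughout that $\lambda$ is \emph{regular}:
$$
\lambda_{\tau,1}>\lambda_{\tau,2}>\dots>\lambda_{\tau,n}\qquad\text{for every }\tau:F\to\C.
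$$
Let $E\subset\C$ be a number field which contains all $\tau(F)$ and over which $\pi_f$ is defined, and let $\cO$ be its ring of integers. For a permissible signature $\varepsilon$, let $H^\bullet(\pi,\varepsilon)$ be the multiplicity space of $\pi_f\times\varepsilon$ in cohomology with coefficients over $E$. There is a complex vector space $\fr a^*$ of dimension
$$
l=r_1\lceil n/2\rceil+r_2n-1
$$
such that $H^\bullet(\pi,\varepsilon)\otimes\C$ is free of rank one over $\wedge^\bullet\fr a^*$; this is the archimedean action, recalled in \S\ref{sec:arch-action}. Define
$$
V\ =\ V(\pi,\varepsilon)\ =\ \{x\in\fr a^*\ :\ x\cdot H^b(\pi,\varepsilon)\subset H^{b+1}(\pi,\varepsilon)\}.
$$
This is an $E$-structure on $\fr a^*$, whose definition involves only the two lowest degrees. The first theorem, proved in \S\ref{sec:proof-rational}, supplies the rational algebra.

\begin{thm}
The algebra $\wedge^\bullet V$ preserves $H^\bullet(\pi,\varepsilon)$, which is a free $\wedge^\bullet V$-module of rank one.
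\end{thm}

In particular, the top-degree period of \cite{BR} is the bottom-degree period times the $l\times l$ determinant of a basis of $V^\vee$ in the dual of $\fr a^*$; see Cor.\,\ref{cor:periods}. For $n=1$ we have $V^\vee=\cO_F^\times\otimes E$, and this determinant is Dirichlet's regulator.

\medskip

Now fix a neat level $K$ and an integral structure on $\cM_\lambda$. For a nonzero ideal $\fr c\subset\cO$, the derived Hecke operators at the places prime to $\fr c$ and to the level act on cohomology modulo $\fr c$; see \S\ref{sec:derived}. Their limits modulo the powers of a prime $\wp$ form the global derived Hecke algebra $\widetilde\T_\wp$. Our main theorem, proved in \S\ref{sec:proof-derived}, says that all these operators come from the same space $V$.

\begin{thm}
There is an integer $D\ge1$ with the following property. For every nonzero ideal $\fr c\subset\cO$ and every derived Hecke operator $t$ of degree $k$ with coefficients in $\cO/\fr c$, there exists $v\in\wedge^kV$ such that
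$$
\langle v\cdot x,\xi\rangle\in\cO\qquad\text{and}\qquad D\,\langle t\,x,\xi\rangle\ \equiv\ \langle v\cdot x,\xi\rangle\pmod{\fr c}
$$
for all integral cohomology classes $x$ of level $K$ belonging to $\pi_f\times\varepsilon$ and all integral homology classes $\xi$.

\smallskip

Consequently, for every prime $\wp$ of $E$, the algebra $\widetilde\T_\wp$ acts on the $\pi_f\times\varepsilon$-part of $\wp$-adic cohomology through $\wedge^\bullet V\otimes_EE_\wp$. If its degree one part generates degree $b+1$ from degree $b$, then its image spans $\wedge^\bullet V\otimes_EE_\wp$.
\end{thm}

The generation property in the last sentence is what Venkatesh proves, in his setting, by the Taylor--Wiles method under hypotheses on Galois representations. Whenever it holds, the derived Hecke action has a rational form that preserves rational cohomology, is independent of $\wp$, and is also a rational form of the archimedean action. Unconditionally, a derived Hecke operator that sends one nonzero rational class of lowest degree to a rational class preserves rational classes in all degrees; see Cor.\,\ref{cor:padic}.

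Let us say what is not proved here. We do not identify $V^\vee$ with a motivic cohomology group; the conjectures of \cite{PV,V} are reduced to this identification, which concerns only the map from degree $b$ to degree $b+1$. We do not prove the generation property. Finally, \cite{PV,V} are written for constant coefficients. Their constructions apply to any $\lambda$, but our method needs $\lambda$ to be regular, and so excludes constant coefficients when $n\ge2$.

\medskip

Both theorems come from a coproduct on $H^\bullet(\pi,\varepsilon)$. We obtain it by restricting to the boundary the cohomology of the residual representation of $\GL_{2n}$ built from two copies of $\pi$; see \S\ref{sec:idea}. Residual classes were studied by Harder \cite{Ha} for $\GL_2$, and by Rohlfs--Speh \cite{RS} and Grobner \cite{Gro} in general; nonvanishing in the lowest degree is the subject of \cite{RS}. We need the exact image in all degrees, which rests on an archimedean statement, Prop.\,\ref{prop:arch}, proved in \S\ref{sec:arch}. The boundary calculation for derived operators in \S\ref{sec:boundary} is a derived Satake transform (compare \cite{V,Ro}), organized like Green's coproduct on a Hall algebra \cite{Gre}. The use of a product of finite rings to obtain uniformity is in the spirit of Scholze's ultraproduct patching \cite{Sch}.

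\bigskip
\section{\bf Cuspidal cohomology and derived Hecke operators}

Let $d=[F:\Q]$, let $\A$ be the ad\`ele ring of $F$, and write $\nu=|\det|$ on any general linear group. The symbol $\times$ between representations denotes normalized parabolic induction. Tensor products of graded spaces and maps follow the Koszul sign rule.

\subsection{Cohomology of arithmetic groups}\label{sec:setup}
Let $\g$ be the complexified Lie algebra of $G(F_\infty)$, let $\g^1$ be the kernel of $d\log\nu$, and let $C$ be the identity component of the standard maximal compact subgroup. For an open compact subgroup $K$ of $G(\A_f)$ put
$$
X_K=G(F)\backslash G(\A)/CK .
$$
This is the product of $\R$ and the space used in \cite{BR}, so the two have the same cohomology. Let $H^\bullet(X,\cM_\lambda)$ be the direct limit over $K$ of the cohomology of $X_K$ with coefficients in the local system of $E$-vector spaces defined by $\cM_\lambda$. We fix a model of $\pi_f$ over $E$ (see \cite[Thm.\,3.13]{Cl}) and set
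$$
H^\bullet(\pi)=\Hom_{G(\A_f)}\big(\pi_f,H^\bullet(X,\cM_\lambda)\big)=\bigoplus_\varepsilon H^\bullet(\pi,\varepsilon),
$$
where $\varepsilon$ runs over the characters of $\pi_0(G(F_\infty))$. We call $\varepsilon$ permissible if $H^\bullet(\pi,\varepsilon)\neq0$. For even $n$ all $\varepsilon$ are permissible, and for odd $n$ exactly one is.

Fix a nonempty finite set $S$ of finite places outside which $\pi$ is unramified. All levels will be of the form $K=K_SK^S\subset\GL_n(\widehat\cO_F)$, with $K^S$ maximal and $K_S$ so small that $K$ is neat. Let $\T^S$ be the spherical Hecke algebra outside $S$, and let $\pi_S=\pi_f^{K^S}$, an absolutely irreducible representation of $G(F_S)$.

We use the following results. The cohomology over $\C$ is the $(\g^1,C)$-cohomology of the space of automorphic forms tensored with the coefficients \cite[Thm.\,18]{Fr}. That space is a direct sum over cuspidal supports, and each summand is spanned by the Laurent coefficients of the corresponding Eisenstein series at the relevant point of the closed positive chamber \cite[\S1]{FS}. For general linear groups, the Hecke eigenvalues outside $S$ determine the cuspidal support \cite[Thm.\,4.4]{JS}. Together with multiplicity one, these show that the generalized eigenspace of $\T^S$ attached to $\pi$ in $H^\bullet(X,\cM_\lambda)^{K^S}$ is $\pi_S\otimes H^\bullet(\pi)$, and that
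\begin{equation}\label{eqn:cusp}
H^\bullet(\pi)\otimes\C\ \cong\ H^\bullet(\g,C;\pi_\infty\otimes\cM_\lambda)\big/\,d\log\nu\wedge H^{\bullet-1}(\g,C;\pi_\infty\otimes\cM_\lambda).
\end{equation}

\subsection{The archimedean action}\label{sec:arch-action}
For $v\mid\infty$ we have $\pi_v=\delta_1\times\dots\times\delta_r$, where the $\delta_i$ are unitary up to a common twist; see \cite{Cl} or \cite[\S2.4]{Ra}. If $v$ is complex, then $r=n$ and the $\delta_i$ are characters. If $v$ is real, then $r=\lceil n/2\rceil$ and the $\delta_i$ are essentially discrete series of $\GL_2(\R)$, together with one character when $n$ is odd.

Replacing $\delta_i$ by $\delta_i\nu^s$, to first order in $s$, gives an extension of $\pi_v$ by itself. Let $x_{v,i}$ be its connecting homomorphism on
$$
H^\bullet(\pi_v):=H^\bullet(\g_v,C_v;\pi_v\otimes\cM_{\lambda,v}).
$$
Under Shapiro's lemma it is the product with the form $d\log\nu$ of the $i$-th block. Let $\tilde{\fr a}_v^*$ be the complex vector space with basis the $x_{v,i}$. By \cite[III.3.3, III.5.1]{BW}, $H^\bullet(\pi_v)$ is free over $\wedge^\bullet\tilde{\fr a}_v^*$ on its part of lowest degree. That degree is $n(n-1)/2$ for complex $v$ and $\lfloor n^2/4\rfloor$ for real $v$. The lowest part is a line, except when $v$ is real and $n$ is even, in which case each of the two signs occurs in it once. Let $b$ be the sum of the lowest degrees, and put
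$$
\fr a^*=\Big(\bigoplus_{v\mid\infty}\tilde{\fr a}_v^*\Big)\Big/\C\cdot\sum_{v,i}x_{v,i}.
$$
As $\sum x_{v,i}$ acts by $d\log\nu$, (\ref{eqn:cusp}) shows that for permissible $\varepsilon$ the space $H^\bullet(\pi,\varepsilon)\otimes\C$ is free of rank one over $\wedge^\bullet\fr a^*$, with a generator in degree $b$. This is the action of \cite{PV}, written for $\GL_n$.

\subsection{Derived Hecke operators}\label{sec:derived}

\subsubsection{\bf The definition}
Fix a $\GL_n(\widehat\cO_F)$-stable $\widehat\cO$-lattice $\widehat\cM$ in $\cM_\lambda\otimes_E\A_{E,f}$. It defines a local system $\cM_\cO$ on $X_K$, with stalk $\cM_\lambda\cap g_f\widehat\cM$ at $g$. Integral cohomology and homology mean $H^\bullet(X_K,\cM_\cO)$ and $H_\bullet(X_K,\cM_\cO^\vee)$. Both are finitely generated. An integral class \emph{belongs to} $\pi_f\times\varepsilon$ if its rational image lies in $\pi_f^K\otimes H^\bullet(\pi,\varepsilon)$.

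Let $A=\cO/\fr c$ with $\fr c\neq0$, and let $S(\fr c)$ be the union of $S$ and the places of $F$ dividing $|A|$. The local system $\cM_A=\cM_\cO/\fr c$ is associated to a representation of $K_{S(\fr c)}$. For $g\in G(\A_f^{S(\fr c)})$ put $K_g=K\cap gKg^{-1}$, and let $p_1,p_2:X_{K_g}\to X_K$ be the projection and the translation by $g$. Then $p_1^*\cM_A=p_2^*\cM_A$. A continuous cohomology class $\alpha\in H^k(K_g^{S(\fr c)},A)$ pulls back to $X_{K_g}$, and defines
$$
T(g,\alpha):H^\bullet(X_K,\cM_A)\to H^{\bullet+k}(X_K,\cM_A),\qquad x\mapsto p_{1*}(\alpha\cup p_2^*x).
$$
A \emph{derived Hecke operator} of degree $k$ is a finite sum of such maps. The local derived Hecke algebras of \cite[\S2]{V} are spanned by the $T(g,\alpha)$ supported at one place, and a product of these over distinct places is again of the form $T(g,\alpha)$. So our definition covers the algebra that they generate. The algebra $\widetilde\T_\wp$ consists of the endomorphisms of $\varprojlim_m H^\bullet(X_K,\cM_{\cO/\wp^m})$ that are limits of compatible sequences of derived Hecke operators.

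\subsubsection{\bf Operators attached to finite modules}
We need a description of these operators that makes sense in all ranks at once. A point $g$ of $G(\A)$ determines the lattice $L=g_f\widehat\cO_F^{\,n}$. Let $Q$ be a finite $\cO_F$-module supported outside $S(\fr c)$. Let $p_1:X_Q\to X_K$ be the finite covering that parametrizes sublattices $L'\subset L$ with $L/L'\cong Q$, and let $p_2:X_Q\to X_K$ be the map that replaces $L$ by $L'$. The isomorphisms $Q\to L/L'$ form an $\Aut(Q)$-torsor on $X_Q$. Hence $\alpha\in H^k(\Aut(Q),A)$ defines a derived Hecke operator
$$
T_{Q,\alpha}(x)=p_{1*}(\alpha\cup p_2^*x).
$$
For $\alpha=1$ this is an ordinary Hecke operator $T_Q$. Put
$$
\cD^k(A)=\bigoplus_QH^k(\Aut(Q),A),
$$
where $Q$ runs over the isomorphism classes of such modules that are locally generated by at most $n$ elements. The same formula makes $\cD^k(A)$ act on the cohomology of $\GL_{2n}$, with any coefficients. Likewise,
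$$
\cD^k_M(A)=\bigoplus_{Q_1,Q_2}H^k(\Aut(Q_1)\times\Aut(Q_2),A)
$$
acts on the cohomology of $M=G\times G$, by operators $T_{Q_1,Q_2,\beta}$.

\begin{lemma}\label{lem:modules}
Let $D_0\geq 1$ annihilate the torsion in $H^\bullet(X_K,\cM_\cO)$. For every derived Hecke operator $t$ of degree $k$ over $A$ there is $t'\in\cD^k(A)$ such that $D_0tx=D_0t'x$ for all integral $x$ belonging to $\pi_f\times\varepsilon$.
\end{lemma}

\begin{proof}
We may take $t=T(g,\alpha)$, with $g$ and $\alpha$ supported on a finite set $\Sigma$ disjoint from $S(\fr c)$. Choose a central $z$ supported on $\Sigma$ such that the entries of $zg$ lie in the maximal ideal at each $v\in\Sigma$. Let $Q$ be the cokernel of $zg$. The map $K_{g,v}\to\Aut(Q_v)$ is surjective by Nakayama's lemma. Its kernel consists of matrices congruent to $1$ modulo $v$, so has pro-order prime to $|A|$. Thus $\alpha$ is inflated from $\Aut(Q)$, and $t=T_{Q,\alpha}\circ T(z,1)^{-1}$. The operator $T(z,1)$ is an automorphism of integral cohomology localized at the primes dividing $\fr c$. Modulo torsion, it acts on the classes $x$ by a scalar $\omega$, which is therefore a unit at these primes. Take $t'=\omega^{-1}T_{Q,\alpha}$.
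\end{proof}

\subsubsection{\bf Families of operators}
Let $(A_a)_{a\in\Omega}$ be any family of rings $A_a=\cO/\fr c_a$, and consider the $E$-algebra
$$
R=\Big(\prod_{a\in\Omega}A_a\Big)\otimes_\Z\Q .
$$
A \emph{family of degree $k$} is an element $t=(t_a)$ of $\prod_a\cD^k(A_a)$. On integral cohomology and homology it defines the $\cO$-bilinear form $(x,\xi)\mapsto(\langle t_ax,\xi\rangle)_a\in R$. Since rational cohomology and homology are dual, this form is an $R$-linear endomorphism of $H^\bullet(X_K,\cM_\lambda)\otimes_ER$, which we again call $t$. An identity between such endomorphisms is the same as a family of congruences that hold after multiplication by one integer independent of $a$.

\begin{lemma}\label{lem:family}
A family $t$ defines an endomorphism of $H^\bullet(X,\cM_\lambda)^{K^S}\otimes R$ that commutes with $G(F_S)$, with $\pi_0(G(F_\infty))$, and with $\T^S$. The same holds for $\GL_{2n}$, and for families in $\prod_a\cD^k_M(A_a)$ acting on the cohomology of $M$.
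\end{lemma}

\begin{proof}
The correspondence $X_Q$ and its torsor are compatible with change of level and with translations at any place outside the support of $Q$. A translation preserves the integral local system after multiplication by a fixed integer. This proves everything except the assertion about $\T^S$.

Let $w\notin S$, with residue field $k_w$, and let $h$ be a spherical Hecke operator at $w$, scaled to act on integral cohomology. If $w\in S(\fr c_a)$, then $h$ commutes with $t_a$ for the reason just given. Otherwise, consider a term $T_{Q,\alpha}$ of $t_a$ and write $Q=Q_w\times Q^w$. Let $\alpha^w$ be the restriction of $\alpha$ to $\Aut(Q^w)$. The difference between $\alpha$ and the inflation of $\alpha^w$ restricts to zero on $\Aut(Q^w)$, so it is killed by the index $|\Aut(Q_w)|$. This index divides $e=|\GL_n(k_w)|$ times a power of $|k_w|$, and $|k_w|$ is a unit in $A_a$. Hence
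$$
e\,T_{Q,\alpha}=e\,T_{Q_w}\circ T_{Q^w,\alpha^w}.
$$
Both factors on the right commute with $h$. Since $e$ does not depend on $a$, the endomorphism $t$ commutes with $h$. For $\GL_{2n}$ the proof is the same, and for $M$ one uses $e^2$.
\end{proof}

In particular $t$ preserves $\pi_S\otimes H^\bullet(\pi,\varepsilon)\otimes R$. By Schur's lemma it acts there through an endomorphism of $H^\bullet(\pi,\varepsilon)\otimes R$.

\bigskip
\section{\bf Residual cohomology and a coproduct}

\subsection{The idea of the proof}\label{sec:idea}
Let $\Lambda$ be the exterior algebra of a vector space, and let $\Delta:\Lambda\to\Lambda\otimes\Lambda$ be the algebra homomorphism with $\Delta x=x\otimes1+1\otimes x$ in degree one. In characteristic zero, the subspace $\Delta(\Lambda)\subset\Lambda\otimes\Lambda$ determines the multiplication of $\Lambda$. Moreover, the multiplications by elements of degree one are exactly the endomorphisms $t$ of degree one for which $t\otimes1+1\otimes t$ preserves this subspace.

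We shall realize $\Delta(\wedge^\bullet\fr a^*)$ as the image of a restriction map from the cohomology of $\GL_{2n}$ to the boundary stratum with Levi subgroup $\GL_n\times\GL_n$. A restriction map is topological. It is therefore defined over $E$, and it commutes with derived Hecke operators. These two properties lead to the two theorems.

\subsection{The parabolic subgroup of type $(n,n)$}

\subsubsection{\bf The weights}
Let $G'=\GL_{2n}/F$, and mark the objects attached to $G'$ with a prime. Let $P=MU$ be the standard parabolic subgroup with $M=G\times G$, and let $\fr u$ be the Lie algebra of $U$. Put
$$
\pi_1=\pi,\qquad\pi_2=\pi\nu^{1-n},\qquad\sigma=\pi_1\otimes\pi_2,\qquad\sigma^+=\pi\nu\otimes\pi\nu^{-n}.
$$
The representation $\pi_2$ has weight $\lambda+(n-1)$. It has the same space $\fr a^*$ as $\pi$. It also has the same permissible signatures, since the twist changes signatures by $(-1)^{n-1}$. Let $\cM_\sigma=\cM_\lambda\otimes\cM_{\lambda+(n-1)}$. The unnormalized inductions of $\sigma$ and $\sigma^+$ to $G'$ are
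$$
I=\pi\nu^{-n/2}\times\pi\nu^{1-n/2},\qquad I^+=\pi\nu^{1-n/2}\times\pi\nu^{-n/2}.
$$
Define a weight $\lambda'$ of $G'$ by
\begin{equation}
\lambda'_{\tau,2i-1}=\lambda'_{\tau,2i}=\lambda_{\tau,i}+i-1\qquad(1\le i\le n).
\end{equation}
It is dominant precisely because $\lambda$ is regular. Put $\cM'=\cM_{\lambda'}$.

With $\rho'=(2n-1,\dots,1,0)$, the entries of $\lambda'_\tau+\rho'$ in positions $2i-1$ and $2i$ are $\lambda_{\tau,i}+2n-i$ and $\lambda_{\tau,i}+2n-i-1$. The shuffle that puts the odd positions first has length $n(n-1)/2$, and its dot action takes $\lambda'$ to $(\lambda,\lambda+n-1)$. The shuffle that puts the even positions first has length $n(n+1)/2$, and gives $(\lambda-1,\lambda+n)$, which is the weight of $\sigma^+$. Put
$$
\ell=dn(n-1)/2.
$$
By Kostant's theorem, $\cM_\sigma$ occurs exactly once in $H^\bullet(\fr u,\cM')$, in degree $\ell$, and the coefficient module of $\sigma^+$ occurs exactly once, in degree $\ell+dn$. Hence \cite[III.3.3]{BW} gives
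\begin{equation}\label{eqn:plus-vanishing}
H^q(\g',C';I^+_\infty\otimes\cM')=0\qquad\text{for }q<\ell+2b+dn .
\end{equation}

\subsubsection{\bf The Kostant class}\label{sec:kostant}
For compatible levels, maximal outside $S$, let $X^P=P(F)\backslash P(\A)/(C\times C)K_P$ and $X^M=X_{K_1}\times X_{K_2}$. There is a natural map $X^P\to X'$, and we write $\res$ for the pull-back along it. There is also a torus bundle $\pr:X^P\to X^M$.

Regard $P$ as a group over $E$ by restriction and extension of scalars. The inclusion $\cM_\sigma\subset H^\ell(\fr u,\cM')$ is a class
$$
\kappa\in H^\ell(\fr u,\Hom(\cM_\sigma,\cM'))^M=H^\ell(P,\Hom(\cM_\sigma,\cM'))
$$
in algebraic group cohomology \cite{Ho}. Restricting it to $P(F)$ gives a class on $X^P$, which over $\C$ is represented by the invariant form given by Kostant's cocycle. The map
$$
\kos:H^\bullet(X^M,\cM_\sigma)\to H^{\bullet+\ell}(X^P,\cM'),\qquad y\mapsto\pr^*y\cup\kappa,
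$$
is the inclusion of one summand in the usual decomposition of the cohomology of a boundary stratum \cite[Ch.\,4]{HR}. It is injective, defined over $E$, and $P(\A_f)$-equivariant in the limit over levels.

We shall need an integral version. The class $\kappa$ is represented by a polynomial cocycle. After multiplying it by an integer, we may assume that on the compact group $P(\widehat\cO_F)$ it takes values in $\Hom(\widehat\cM_\sigma,\widehat\cM')$. Through the $K_P$-torsor on $X^P$, this continuous cocycle defines a class with $\widehat\cO$-coefficients. Over $\A_{E,f}$ this class agrees with the one defined through $P(F)$, because the function $g\mapsto g_f$ identifies the two $P(\A_f)$-torsors involved. A finitely generated $\cO$-module is the fibre product of its extensions to $E$ and $\widehat\cO$ over its extension to $\A_{E,f}$. So the two classes come from one integral class, still written $\kappa$. By construction, \emph{its reduction modulo $\fr c$ is pulled back from the cohomology of the group $K_{P,S(\fr c)}$.}

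\subsection{The image of the residual classes}
Let $\mathrm{Eis}(f,s)$ be the Eisenstein series attached to $f\in I^+$, with the inducing representation twisted by $\nu^s\otimes\nu^{-s}$. By \cite{MW} it has at most a simple pole at $s=0$, and the residues form an irreducible representation $J=\otimes_v J_v$, where $J_v$ is the Langlands quotient of $I_v^+$. The constant term along $P$ embeds $J$ into $I$. For finite $v\notin S$, the subspace $J_v\subset I_v$ contains the spherical vector, by the Gindikin--Karpelevich formula. For $v\mid\infty$ it is the unique irreducible submodule of $I_v$.

Let $v\mid\infty$. Evaluation at the identity is a $P(F_v)$-equivariant map $J_v\to\sigma_v$. It induces
$$
r_v:H^{\bullet}(\g'_v,C'_v;J_v\otimes\cM'_v)\to H^{\bullet}(\fr p_v,C_v\times C_v;\sigma_v\otimes\cM'_v)\ \cong\ H^\bullet(\pi_{1,v})\otimes H^\bullet(\pi_{2,v}).
$$
Here $\fr p_v$ is the Lie algebra of $P(F_v)$. The isomorphism, which shifts degrees, is inverse to the product with Kostant's cocycle; the other constituents of $H^\bullet(\fr u,\cM')$ have the wrong infinitesimal character. Let $B_v$ be the space of classes of lowest degree on the right that are fixed by the diagonal action of $\pi_0(G(F_v))$. We postpone the proof of the next statement to \S\ref{sec:arch}.

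\begin{proposition}\label{prop:arch}
The image of $r_v$ is $\Delta(\wedge^\bullet\tilde{\fr a}_v^*)\cdot B_v$.
\end{proposition}

For permissible $\varepsilon$ put
$$
W_\varepsilon=\Delta(\wedge^\bullet\fr a^*)\cdot\big(H^b(\pi_1,\varepsilon)\otimes H^b(\pi_2,\varepsilon)\big)\ \subset\ H^\bullet(\pi_1,\varepsilon)\otimes H^\bullet(\pi_2,\varepsilon)\otimes\C,
$$
and let $W=\bigoplus_\varepsilon W_\varepsilon$. It lives in degrees $2b,\dots,2b+l$. The Hecke eigenvalues of $J$ outside $S$ lie in $E$, since $I$ is the unnormalized induction of $\sigma$. Let $\cE^\bullet\subset H^\bullet(X',\cM')^{K'^S}$ be their generalized eigenspace.

\begin{proposition}\label{prop:image}
For $q\le2b+l$ we have $\res(\cE^{q+\ell})\otimes\C=\kos(\sigma_S\otimes W^q)$.
\end{proposition}

\begin{proof}
Write $\mathrm{Eis}(f,s)=\sum_{m\ge-1}c_m(f)s^m$. Let $\cA_m$ be the span of the $c_i(f)$ with $i\le m$, and let $\cA=\bigcup_m\cA_m$. Thus $\cA_{-1}=J$. By the results recalled in \S\ref{sec:setup}, $\cE^\bullet\otimes\C$ is the image of $H^\bullet(\g',C';\cA\otimes\cM')^{K'^S}$.

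For $m\ge0$, the map $f\mapsto c_m(f)$ is an equivariant surjection $I^+\to\cA_m/\cA_{m-1}$. It is injective, because the part of the constant term of $c_m(f)$ with the exponent of $\sigma^+$ is $f\cdot(\log\mathsf h)^m/m!$, where $\mathsf h$ is the Iwasawa extension of $\nu\otimes\nu^{-1}$. Since $l<dn$, (\ref{eqn:plus-vanishing}) shows that $(\cA/J)\otimes\cM'$ has no cohomology in degree $q+\ell$. Hence $\cE^{q+\ell}\otimes\C$ is the image of
$$
H^{q+\ell}(\g',C';J_\infty\otimes\cM')\otimes J_f^{K'^S}.
$$

The pull-back of a closed automorphic differential form to $X^P$ is cohomologous to its constant term. So on this space $\res$ is the tensor product of $\otimes_vr_v$ with the evaluation map $J_f^{K'^S}\to\sigma_S$, followed by the quotient maps (\ref{eqn:cusp}) for $\pi_1,\pi_2$ and by $\kos$. The evaluation map is nonzero and $M(F_S)$-equivariant, hence surjective. By Prop.\,\ref{prop:arch}, the image of $\otimes_vr_v$ in $H^\bullet(\pi_1)\otimes H^\bullet(\pi_2)\otimes\C$ is $W$.
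\end{proof}

\subsection{The theorem on rational structures}\label{sec:proof-rational}
For an exterior algebra $\Lambda$, let $\Delta_1x$ be the component of $\Delta x$ in $\Lambda\otimes\Lambda^1$. If $\mu$ denotes multiplication, then
\begin{equation}\label{eqn:euler}
\mu(\Delta_1x)=kx\qquad\text{for }x\in\Lambda^k .
\end{equation}

\begin{theorem}\label{thm:rational}
Let $\varepsilon$ be permissible, let $V=V(\pi,\varepsilon)$, and let $h_i$ be a generator of the $E$-line $H^b(\pi_i,\varepsilon)$. Then $H^\bullet(\pi_i,\varepsilon)=\wedge^\bullet V\cdot h_i$ for $i=1,2$.
\end{theorem}

\begin{proof}
The maps $\res$ and $\kos$ are defined over $E$, and $\kos$ is injective. By Prop.\,\ref{prop:image}, $W$ is defined over $E$, and so is its eigenspace $W_\varepsilon$.

Let $\Lambda=\wedge^\bullet\fr a^*$ and $\Lambda_i=\{x\in\Lambda:xh_i\in H^\bullet(\pi_i,\varepsilon)\}$. These are graded $E$-structures on $\Lambda$, with $\Lambda_i^0=E$ and $\Lambda_1^1=V$. The map $z\mapsto z\cdot(h_1\otimes h_2)$ identifies $\Lambda_1\otimes_E\Lambda_2$ with the rational classes, and $\Delta(\Lambda)$ with $W_\varepsilon$. The projections of $\Delta(\Lambda)$ to $\Lambda\otimes\Lambda^0$ and to $\Lambda^0\otimes\Lambda$ are thus isomorphisms defined over $E$, and both send $\Delta x$ to $x$. Therefore
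$$
x\in\Lambda_1\iff\Delta x\in\Lambda_1\otimes\Lambda_2\iff x\in\Lambda_2 .
$$
So $\Lambda_1=\Lambda_2$ and $\Delta_1(\Lambda_1^k)\subset\Lambda_1^{k-1}\otimes V$. By (\ref{eqn:euler}) and induction on $k$ we get $\Lambda_1^k\subset\wedge^kV$. The two sides have the same dimension over $E$.
\end{proof}

Fix a basis $x_1,\dots,x_l$ of $\fr a^*$ consisting of all the $x_{v,i}$ but one. For an $E$-basis $u_1,\dots,u_l$ of $V^\vee$, define
$$
\Reg(\pi,\varepsilon)=\det\big(\langle x_i,u_j\rangle\big)\in\C^\times/E^\times .
$$
The periods $\fr p^\varepsilon(\pi)$ and $\fr q^\varepsilon(\pi)$ of \cite{BR} depend on choices of archimedean generators in degrees $b$ and $b+l$. We take the second generator to be $x_1\cdots x_l$ times the first.

\begin{cor}\label{cor:periods}
Up to $E^\times$ we have $\fr q^\varepsilon(\pi)=\fr p^\varepsilon(\pi)\Reg(\pi,\varepsilon)$. Hence, with $\tilde\varepsilon=(-1)^{n-1}\varepsilon$, the product $\fr p^\varepsilon(\pi)\fr q^{\tilde\varepsilon}(\tilde\pi)$ used in \cite{BR} to normalize $L(1,\Ad^0,\pi)$ equals
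$$
\fr p^\varepsilon(\pi)\cdot\fr p^{\tilde\varepsilon}(\tilde\pi)\cdot\Reg(\tilde\pi,\tilde\varepsilon)\qquad\text{up to }E^\times .
$$
\end{cor}

\begin{proof}
Let $\vartheta$ be the class of degree $b$ attached to a nonzero rational Whittaker vector. The periods are defined by requiring $\vartheta/\fr p^\varepsilon(\pi)$ and $x_1\cdots x_l\vartheta/\fr q^\varepsilon(\pi)$ to be rational. Now $x_1\cdots x_l/\Reg(\pi,\varepsilon)$ generates $\wedge^lV$, so Thm.\,\ref{thm:rational} applies.
\end{proof}

\bigskip
\section{\bf Boundary calculations and the derived Hecke action}

\subsection{A lemma on exterior algebras}
Let $R$ be a commutative $E$-algebra and $\Lambda=\wedge^\bullet V\otimes_ER$.

\begin{lemma}\label{lem:linear}
Let $t$ be an $R$-linear endomorphism of $\Lambda$ of degree $k\ge1$. Let $u=\sum_{j\ge0}u_j$ be an endomorphism of $\Lambda\otimes_R\Lambda$, where $u_j$ has bidegree $(k-j,j)$. Suppose that
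\begin{enumerate}
\item $u_0=t\otimes1$;
\item $u_1\in\Lambda^{k-1}\otimes\End^1(\Lambda)$, with $\Lambda^{k-1}$ acting by left multiplication;
\item $u(\Delta\Lambda^i)\subset\Delta\Lambda^{i+k}$ whenever $i+k\le l$.
\end{enumerate}
Then $t$ is left multiplication by $t(1)$.
\end{lemma}

\begin{proof}
We may assume $k\le l$, and need only consider $x\in\Lambda^i$ with $i+k\le l$. Write $u(\Delta x)=\Delta x'$. The components in $\Lambda\otimes\Lambda^0$ give $x'=tx$. By (2), $u_1(x\otimes1)=\theta\cdot(x\otimes1)$ with $\theta=u_1(1\otimes1)$. So the components in $\Lambda\otimes\Lambda^1$ give
$$
\Delta_1(tx)=(t\otimes1)\Delta_1x+\theta\cdot(x\otimes1).
$$
Put $v=t(1)$. Taking $x=1$ shows that $\theta=\Delta_1v$. Since $\Delta$ is multiplicative, we also have
$$
\Delta_1(vx)=(v\otimes1)\Delta_1x+\Delta_1v\cdot(x\otimes1).
$$
Thus $t'(x)=tx-vx$ satisfies $t'(1)=0$ and $\Delta_1(t'x)=(t'\otimes1)\Delta_1x$. If $t'$ vanishes on $\Lambda^{i-1}$, then $\Delta_1(t'x)=0$, and $t'x=0$ by (\ref{eqn:euler}). The lemma follows by induction on $i$.
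\end{proof}

\subsection{Derived Hecke operators on the boundary}\label{sec:boundary}
Let $A=\cO/\fr c$. The correspondence $X'_Q$ pulls back along $X^P\to X'$ to a finite covering $X^P_Q$ of $X^P$. By the Iwasawa decomposition, each sublattice $L'$ is obtained from $L$ by a translation by an element of $P(\A_f^{S(\fr c)})$, unique modulo $K_P$. So $p_2$ lifts to a map $X^P_Q\to X^P$. In this way $t\in\cD^k(A)$ acts on $H^\bullet(X^P,\cM'_A)$, and
\begin{equation}\label{eqn:res}
t\circ\res=\res\circ t .
\end{equation}

\begin{proposition}\label{prop:satake}
There is an $A$-linear map $\nabla:\cD^k(A)\to\cD^k_M(A)$, independent of the level at $S$, such that
\begin{enumerate}
\item $t(\pr^*y\cup\kappa)=\pr^*\big((\nabla t)y\big)\cup\kappa$ for all $y\in H^\bullet(X^M,\cM_{\sigma,A})$;
\item $\nabla(Q,\alpha)$ is the sum of $|Q|^n\cdot(Q,0,\alpha)$ and of terms $(Q_1,Q_2,\beta)$ with $|Q_1|<|Q|$.
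\end{enumerate}
\end{proposition}

\begin{proof}
By the last sentence of \S\ref{sec:kostant}, $p_1^*\kappa=p_2^*\kappa$ modulo $\fr c$. By the projection formula it is enough to compute $T_{Q,\alpha}(\pr^*y)$.

At a point of $X^P$ the lattice $L$ lies in an exact sequence $0\to L_1\to L\to L_2\to0$, where $L_1$ and $L_2$ are the lattices attached to the image of the point in $X^M$. A sublattice $L'$ determines $L_1'=L'\cap L_1$ and its image $L_2'\subset L_2$. Fix $Q_1,Q_2$, and let $Z\subset X^P_Q$ be the open and closed subset on which $L_i/L_i'\cong Q_i$. If $Z$ is nonempty, then $Q$ is an extension of $Q_2$ by $Q_1$. In particular $|Q_1||Q_2|=|Q|$, and both modules are locally generated by at most $n$ elements.

Let $Y$ be the pull-back of $X_{Q_1}\times X_{Q_2}$ along $\pr$. It carries a torsor under $\Gamma=\Aut(Q_1)\times\Aut(Q_2)$. Let $\Xi\subset\Ext^1(Q_2,Q_1)$ be the $\Gamma$-set of extension classes with middle term isomorphic to $Q$, and let $Y_\Xi\to Y$ be the associated covering. The extension class of $L/L'$ gives a factorization
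$$
Z\to Y_\Xi\to Y .
$$
Choose a splitting of $L\to L_2$. The lattices $L'$ with given $L_1',L_2'$ are then parametrized by $\Hom(L_2',Q_1)$, and the extension class is given, up to sign, by the connecting map in
$$
0\to\Hom(Q_2,Q_1)\to\Hom(L_2,Q_1)\to\Hom(L_2',Q_1)\to\Ext^1(Q_2,Q_1)\to0 .
$$
So $Z\to Y_\Xi$ has constant degree $e=|Q_1|^n/|\Hom(Q_2,Q_1)|$.

For $\zeta\in\Xi$, the automorphism group of the corresponding short exact sequence is a subgroup of $\Aut(Q)$. It is an extension of the stabilizer $\Gamma_\zeta$ by $\Hom(Q_2,Q_1)$, a group whose order is invertible in $A$. The restriction of $\alpha$ to it is therefore inflated from a class $\alpha_\zeta\in H^k(\Gamma_\zeta,A)$. Thus the class $\alpha$ on $Z$ is pulled back from $Y_\Xi$, and its push-forward to $Y$ is the pull-back of
$$
\beta=e\sum_{\zeta\in\Gamma\backslash\Xi}\mathrm{cores}^\Gamma_{\Gamma_\zeta}(\alpha_\zeta)\ \in\ H^k(\Gamma,A).
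$$
On $Z$, the class $p_2^*\pr^*y$ is the pull-back of the class $p_2^*y$ on $X_{Q_1}\times X_{Q_2}$. By the projection formula and base change for finite coverings, $Z$ contributes $\pr^*(T_{Q_1,Q_2,\beta}\,y)$.

Define $\nabla(Q,\alpha)$ as the sum of these $(Q_1,Q_2,\beta)$. This proves (1). If $|Q_1|=|Q|$, then $Q_2=0$, $Q_1=Q$, the set $\Xi$ is a point, and $\beta=|Q|^n\alpha$. This proves (2).
\end{proof}

Next we compute the matrix coefficients of $T_{Q_1,Q_2,\beta}$ in the second variable. Let $y$ be an integral cohomology class of degree $m$ on $X_{K_2}$, and $\eta$ an integral homology class of degree $m+j$. Let
$$
\gamma=\gamma(Q_2,y,\eta)\in H_j(\Aut(Q_2),A)
$$
be the image of $p_2^*y\cap p_1^!\eta$ under the classifying map of the torsor on $X_{Q_2}$, where $p_1^!$ is the transfer. Denote slant products by $/$. The compatibility of slant, cup and cap products gives, for $x\in H^i(X_{K_1},\cM_A)$,
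\begin{equation}\label{eqn:slant}
T_{Q_1,Q_2,\beta}(x\times y)/\eta\ =\ (-1)^{ij}\,T_{Q_1,\beta/\gamma}(x).
\end{equation}
Here $\beta/\gamma\in H^{k-j}(\Aut(Q_1),A)$, and the sign is the Koszul sign.

If $j<0$, then $\gamma=0$. Suppose that $j=0$ and that $y$ belongs to $\pi_2$. Let $\chi(Q_2)$ be the eigenvalue of $T_{Q_2}$ on $\pi_2$. It is integral at the primes dividing $\fr c$, since $T_{Q_2}$ acts on integral cohomology localized at these primes. Then $\gamma=\chi(Q_2)\langle y,\eta\rangle$ in $H_0(\Aut(Q_2),A)=A$, so that
\begin{equation}\label{eqn:slant-zero}
\beta/\gamma=\langle y,\eta\rangle\,\chi(Q_2)\,\beta|_{\Aut(Q_1)}.
\end{equation}
Let $\Phi:\cD^k(A)\to\cD^k(A)$ be $\nabla$ followed by the map $(Q_1,Q_2,\beta)\mapsto\chi(Q_2)\,(Q_1,\beta|_{\Aut(Q_1)})$. By Prop.\,\ref{prop:satake}(2), $\Phi$ is triangular for the filtration by $|Q|$, with the units $|Q|^n$ on the diagonal. Hence \emph{$\Phi$ is bijective}.

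\subsection{The main theorem on derived Hecke operators}\label{sec:proof-derived}

\begin{proposition}\label{prop:families}
Every family $t$ of degree $k$ acts on $H^\bullet(\pi,\varepsilon)\otimes R$ as an element of $\wedge^kV\otimes R$.
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$ each $t_a$ is an ordinary Hecke operator, and $t$ acts by the family of its eigenvalues.

Let $k\ge1$. Put $s_a=\Phi^{-1}(t_a)$ and $u_a=\nabla s_a$. The family $s$ acts on the cohomology of $X'$ and $X^P$, and the family $u$ on that of $X^M$. By Lemma \ref{lem:family} and Schur's lemma, $u$ induces an endomorphism of
$$
H^\bullet(\pi_1,\varepsilon)\otimes H^\bullet(\pi_2,\varepsilon)\otimes R .
$$
By Thm.\,\ref{thm:rational} this module is $\Lambda\otimes_R\Lambda$, with $\Lambda=\wedge^\bullet V\otimes R$, and the $E$-form of $W_\varepsilon$ spans $\Delta(\Lambda)$ over $R$. We check the three conditions of Lemma \ref{lem:linear}.

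Write $u=\sum_{j\in\Z}u_j$ with $u_j$ of bidegree $(k-j,j)$. Each matrix coefficient of $u_j$ in the second variable is obtained, up to a nonzero scalar, by fixing an integral class $y$ belonging to $\pi_{2,f}\times\varepsilon$ and an integral homology class $\eta$. By (\ref{eqn:slant}), this coefficient is the endomorphism of $H^\bullet(\pi,\varepsilon)\otimes R$ defined by a family of degree $k-j$. For $j<0$ the family is zero. For $j=0$ it is $\langle y,\eta\rangle\Phi(s)=\langle y,\eta\rangle t$ by (\ref{eqn:slant-zero}), so $u_0=t\otimes1$. For $j=1$ it acts through $\Lambda^{k-1}$ by the induction hypothesis. This gives (1) and (2).

For (3), let $i+k\le l$ and let $w\in\sigma_S\otimes W_\varepsilon^{2b+i}$ be rational. By Prop.\,\ref{prop:image}, $\kos(w)=\res(z)$ for some $z\in\cE^{\ell+2b+i}$. The maps $\res$ and $\kos$ come from maps on integral cohomology, with transposes on integral homology. So (\ref{eqn:res}) and Prop.\,\ref{prop:satake}(1), applied for every $a$, give the following identity over $R$:
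$$
\kos(uw)=s\,\kos(w)=s\,\res(z)=\res(sz).
$$
By Lemma \ref{lem:family} for $G'$, we have $sz\in\cE^{\ell+2b+i+k}\otimes R$. Applying Prop.\,\ref{prop:image} again, and using that $\kos$ is injective, we find that $uw$ lies in the $R$-span of the rational classes in $\sigma_S\otimes W$. Since $u$ preserves signatures, (3) follows. Lemma \ref{lem:linear} now completes the induction.
\end{proof}

\begin{theorem}\label{thm:derived}
Let $\pi$ be cuspidal of regular weight, let $\varepsilon$ be permissible, and fix the level $K$ and the lattice $\widehat\cM$. There is an integer $D\ge1$ such that, for every $\fr c\ne0$ and every derived Hecke operator $t$ of degree $k$ over $\cO/\fr c$, some $v\in\wedge^kV(\pi,\varepsilon)$ satisfies
$$
\langle v\cdot x,\xi\rangle\in\cO,\qquad D\langle tx,\xi\rangle\equiv\langle v\cdot x,\xi\rangle\pmod{\fr c}
$$
for all integral classes $x$ belonging to $\pi_f\times\varepsilon$ and all $\xi\in H_\bullet(X_K,\cM_\cO^\vee)$.
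\end{theorem}

\begin{proof}
Operators of degree greater than $\dim X_K$ vanish, so we may fix $k$. By Lemma \ref{lem:modules} it is enough to treat $t\in\cD^k(\cO/\fr c)$. Let $\Omega$ be the set of \emph{all} such pairs $a=(\fr c_a,t_a)$, and consider the tautological family $(t_a)$.

Choose a basis $v_1,\dots,v_m$ of $\wedge^kV$, scaled so that all $\langle v_ix,\xi\rangle$ lie in $\cO$. By Prop.\,\ref{prop:families} there are $c_1,\dots,c_m\in R$ such that
$$
(\langle t_ax,\xi\rangle)_a=\sum_ic_i\langle v_ix,\xi\rangle\qquad\text{in }R
$$
for all $x$ and $\xi$. These classes range over finitely generated $\cO$-modules. Hence there are an integer $D\ge1$ and elements $c_{i,a}\in\cO/\fr c_a$ with $D\langle t_ax,\xi\rangle=\sum_ic_{i,a}\langle v_ix,\xi\rangle$ for all $a$, $x$ and $\xi$. Given $a$, lift the $c_{i,a}$ to $\cO$ and take $v=\sum_ic_{i,a}v_i$.
\end{proof}

\begin{cor}\label{cor:padic}
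Suppose that $\pi_f^K\neq0$, let $\wp$ be any prime of $E$, and put $H^\bullet_E=\pi_f^K\otimes H^\bullet(\pi,\varepsilon)$. Every $t\in\widetilde\T_\wp\otimes E_\wp$ of degree $k$ acts on $H^\bullet_E\otimes E_\wp$ as an element of $\wedge^kV\otimes E_\wp$. In particular:
\begin{enumerate}
\item The action is graded commutative, and an operator that kills degree $b$ kills all degrees.
\item If $t$ sends one nonzero class of $H^b_E$ into $H^{b+k}_E$, then $t$ preserves $H^\bullet_E$, and acts on it as an archimedean operator in $\wedge^kV$.
\item If $\widetilde\T_\wp^1\cdot H^b_E$ spans $H^{b+1}_E\otimes E_\wp$, then the image of $\widetilde\T_\wp\otimes E_\wp$ is $\wedge^\bullet V\otimes E_\wp$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume $t\in\widetilde\T_\wp$. Applying the theorem with $\fr c=\wp^m$ for all $m$, we see that the bilinear form $D\langle tx,\xi\rangle$ is a $\wp$-adic limit of forms $\langle v_mx,\xi\rangle$ with $v_m\in\wedge^kV$. The forms coming from $\wedge^kV\otimes E_\wp$ make up a linear subspace of a finite-dimensional space, so this subspace is closed and contains the limit. The remaining assertions hold because $H^\bullet(\pi,\varepsilon)$ is free of rank one over $\wedge^\bullet V$.
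\end{proof}

\bigskip
\section{\bf The archimedean calculation}\label{sec:arch}

It remains to prove Prop.\,\ref{prop:arch}. We fix an archimedean place $v$ and omit it from the notation.

\subsection{Reduction to blocks}
Write $\pi=\delta_1\times\dots\times\delta_r$, with $\delta_i$ a representation of $\GL_{n_i}$. There are a real number $c$ and numbers $a_i\in\frac12\Z$ as follows. In the complex case $\delta_i=(z/\bar z)^{a_i}\nu^c$. In the real case either $n_i=2$ and $\delta_i$ has infinitesimal character $(c+a_i,c-a_i)$ with $a_i>0$, or $n_i=1$, $a_i=0$ and $\delta_i$ is $\nu^c$ times a sign character. Since $\lambda$ is regular, the entries of the infinitesimal character of $\pi$ differ by at least $2$. So $|a_i-a_j|\ge2$ for $i\neq j$, and $a_i\ge1$ when $n_i=2$.

Put $\delta_i^-=\delta_i\nu^{-n/2}$ and $\delta_i^+=\delta_i\nu^{1-n/2}$. Then
$$
I=\delta_1^-\times\dots\times\delta_r^-\times\delta_1^+\times\dots\times\delta_r^+ .
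$$
Let $I_i=\delta_i^-\times\delta_i^+$, and let $J_i$ be its unique irreducible submodule. It is a character if $n_i=1$, and a twist of a Speh representation of $\GL_4(\R)$ if $n_i=2$. Let $x_i^\pm$ be the operator on cohomology obtained by deforming $\delta_i^\pm$ as in \S\ref{sec:arch-action}.

\begin{lemma}\label{lem:reorder}
There is an isomorphism $I_1\times\dots\times I_r\to I$ which carries $J_1\times\dots\times J_r$ onto $J$, and which commutes on cohomology with all the $x_i^\pm$.
\end{lemma}

\begin{proof}
For $i\ne j$ and real $s$ with $|s|\le|a_i-a_j|$, the representation $\delta_i\nu^s\times\delta_j$ is irreducible. This follows from \cite[Thm.\,6.2]{JL} in the complex case, and from Speh's reducibility criterion \cite{Mo} in the real case. In particular $\delta_i^+\times\delta_j^-$ is irreducible. The standard intertwining integral $\delta_i^+\times\delta_j^-\to\delta_j^-\times\delta_i^+$ is in its range of absolute convergence. So it is holomorphic in the parameters and nonzero, and hence an isomorphism.

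Composing these operators for $i<j$ gives the required isomorphism. By holomorphy it extends to the first-order deformations, so it commutes with their connecting homomorphisms. The $J_i$ are unitary up to a common twist, and unitary parabolic induction is irreducible for general linear groups \cite{Vo}. Hence $J_1\times\dots\times J_r$ is irreducible, and its image is the unique irreducible submodule $J$ of $I$.
\end{proof}

Let $\g_i$ and $C_i$ be the Lie algebra and the connected maximal compact subgroup of $\GL_{2n_i}$. We apply Shapiro's lemma and Kostant's theorem to the parabolic subgroup of type $(2n_1,\dots,2n_r)$, as in \cite[III.3.3]{BW}. Let $\tau_i$ be modules with the same generalized infinitesimal characters as the $I_i$. Only one Kostant constituent contributes, and it does not depend on the $\tau_i$. We obtain an isomorphism, natural in the $\tau_i$,
\begin{equation}\label{eqn:blocks}
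H^{\bullet+m}\big(\g',C';(\tau_1\times\dots\times\tau_r)\otimes\cM'\big)\ \cong\ \Big(\bigotimes_iH^\bullet(\g_i,C_i;\tau_i\otimes\cM_i)\Big)^\Sigma .
\end{equation}
Here $m$ is a fixed shift, the $\cM_i$ are irreducible finite-dimensional representations in which we have absorbed the modulus character, and $\Sigma$ is the finite group of components of the intersection of $C'$ with the Levi subgroup.

\subsection{A single block}
By \cite[III.3.3]{BW}, $H^\bullet(\g_i,C_i;I_i\otimes\cM_i)$ is free over the exterior algebra on $x_i^-,x_i^+$, generated by its part $B_i$ of lowest degree. Put $y_i=x_i^-+x_i^+$. This is the product with $d\log\nu$.

\begin{lemma}\label{lem:block}
The image of $H^\bullet(\g_i,C_i;J_i\otimes\cM_i)\to H^\bullet(\g_i,C_i;I_i\otimes\cM_i)$ is $B_i\oplus y_iB_i$.
\end{lemma}

\begin{proof}
On both sides, $(\g_i,C_i)$-cohomology is $(\g_i^1,C_i)$-cohomology tensored with the exterior algebra on $y_i$. The $(\g_i^1,C_i)$-cohomology of $I_i\otimes\cM_i$ lies in two consecutive degrees $q_0$ and $q_0+1$. So it suffices to prove two things about $(\g_i^1,C_i)$-cohomology: the map is bijective in degree $q_0$, and its source vanishes in degree $q_0+1$.

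Suppose $n_i=1$. Then $J_i\otimes\cM_i$ is the trivial $(\g_i,C_i)$-module, embedded as the constants in the functions on the projective line. So $q_0=0$ and the map on $H^0$ is bijective. Also $H^1(\g_i^1,C_i;\C)=0$.

Suppose $n_i=2$, and write $a=a_i$. On the identity component of $\GL_4(\R)$, the Speh representation is the sum of two modules $A_{\fr q}$ with Levi subgroup $\GL_2(\C)$. Its cohomology is two-dimensional in each of the degrees $3$ and $6$, and zero in all other degrees \cite{Sp,VZ}. For $I_i$, the relevant Kostant representative has length $1$, and each discrete series has two-dimensional cohomology in degree $1$, containing each sign once. So $q_0=3$, and taking invariants under the components of $\mathrm S(\mathrm O(2)\times\mathrm O(2))$ gives $\dim B_i=2$.

It remains to prove injectivity in degree $3$. For this we show that $I_i\otimes\cM_i$ has no nonzero cochains of degree $2$. Let $\fr s$ be the space of traceless symmetric $4\times4$ matrices, and write the weights of $\SO(2)\times\SO(2)$ as $(m_1,m_2)$. By Frobenius reciprocity, a nonzero cochain of degree $q$ gives a weight that occurs both in $\wedge^q\fr s\otimes\cM_i^\vee$ and in $\delta_i^-\otimes\delta_i^+$. The weights of $\delta_i^-\otimes\delta_i^+$ satisfy $|m_1|,|m_2|\ge2a+1$. The weights of $\fr s$ satisfy $|m_1|+|m_2|\le2$. Up to twist, $\cM_i$ has highest weight $(a-1,a-1,1-a,1-a)$, so its weights satisfy $|m_1|+|m_2|\le4(a-1)$. Therefore
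$$
2q+4(a-1)\ \ge\ 4a+2,
$$
that is, $q\ge3$.
\end{proof}

\begin{proof}[\bf Proof of Prop.\,\ref{prop:arch}]
Taking $\Sigma$-invariants is exact, and $\Sigma$ commutes with the $x_i^\pm$. So Lemma \ref{lem:reorder}, the isomorphism (\ref{eqn:blocks}) and Lemma \ref{lem:block} show that the image of
$$
H^\bullet(\g',C';J\otimes\cM')\to H^\bullet(\g',C';I\otimes\cM')
$$
is the module generated under $y_1,\dots,y_r$ by the whole lowest-degree part of the target.

Now apply Shapiro's lemma for $P$. Evaluation at the identity identifies the target with the invariants in $H^\bullet(\pi_1)\otimes H^\bullet(\pi_2)$ of the group $(C'\cap M)/(C\times C)$, which is the diagonal copy of $\pi_0(G(F_v))$. Under this identification the lowest-degree part is $B_v$, the operator $x_i^-$ is $x_{v,i}\otimes1$, and $x_i^+$ is $1\otimes x_{v,i}$. Thus $y_i=\Delta(x_{v,i})$, and the image of $r_v$ is $\Delta(\wedge^\bullet\tilde{\fr a}_v^*)\cdot B_v$.
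\end{proof}

\end{document}
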